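\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}
\numberwithin{proposition}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\px}{\partial_x}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ep}{\varepsilon}
\newcommand{\te}{\tilde\varepsilon}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Inelastic collision of two solitons of arbitrary speeds\\ for the BBM equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the collision of two solitons for the BBM equation, written for $\lambda\in(0,1)$ as
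$$(1-\lambda\px^2)\partial_t u+\px(\px^2u-u+u^2)=0 .$$
First, we prove that the collision is inelastic for \emph{every} pair of speeds: a solution which converges in $H^1$ to a sum of two solitons as $t\to-\infty$ never converges to a sum of solitons as $t\to+\infty$. This was known in two perturbative regimes.
Second, for nearly equal speeds $\pm\mu_0$, we show that the $H^1$ norm of the residue left by the collision is equivalent to
$$\tfrac{16\sqrt{15}}{25}\,\lambda^2\mu_0^{5/2}|\ln\mu_0|\qquad\text{as }\mu_0\to0,$$
and we compute the leading term of the change of the speeds. This closes the gap between the upper and lower bounds of Martel and Merle.
\end{abstract}

\section{Introduction}

We consider, for $\lambda\in(0,1)$, the equation
\begin{equation}\label{BBM}\tag{BBM}
\cS(u):=(1-\lambda\px^2)\partial_tu+\px(\px^2u-u+u^2)=0,\qquad t,x\in\RR .
\end{equation}
For each $\lambda$, it is equivalent to the Benjamin--Bona--Mahony equation \cite{BBM}
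\begin{equation}\label{std}
(1-\px^2)\partial_t\mathcal U+\px(\mathcal U+\mathcal U^2)=0,
\end{equation}
through the change of variables
\begin{equation}\label{chv}
x'=\lambda^{1/2}\Big(x-\frac t{1-\lambda}\Big),\qquad t'=\frac{\lambda^{3/2}}{1-\lambda}\,t,\qquad u(t',x')=\frac{1-\lambda}{\lambda}\,\mathcal U(t,x).
\end{equation}
Solutions of \eqref{BBM} in $H^1$ are global and conserve
$$M(u)=\int\big(u^2+\lambda u_x^2\big),\qquad \cE(u)=\int\big(u_x^2+u^2-\tfrac23u^3\big).$$
The solitons are the solutions $Q_\mu(x-\mu t-x_0)$, where $\mu>-1$ and
$$Q_\mu(x)=(1+\mu)\,Q\Big(\sqrt{\tfrac{1+\mu}{1+\lambda\mu}}\;x\Big),\qquad Q(x)=\frac{3}{2\cosh^2(x/2)} .$$
They correspond to the solitons of \eqref{std} of speed $c=(1+\lambda\mu)/(1-\lambda)>1$.

A solution $u$ is called an \emph{outgoing $N$-soliton} if there are speeds $\mu_1>\dots>\mu_N>-1$ and functions $y_j(t)$ such that, as $t\to+\infty$,
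\begin{equation}\label{out}
\Big\|u(t)-\sum_{j=1}^NQ_{\mu_j}(\cdot-y_j(t))\Big\|_{H^1}\to0,\qquad y_j(t)-y_{j+1}(t)\to+\infty .
\end{equation}
It is an \emph{ingoing $N$-soliton} if the solution $u(-t,-x)$ is an outgoing $N$-soliton. El Dika and Martel \cite{DiMa} proved that for any distinct speeds and any $x_j\in\RR$, exactly one solution satisfies \eqref{out} with $y_j(t)=\mu_jt+x_j$. A \emph{pure} multi-soliton is both ingoing and outgoing; it describes an elastic collision.

\subsection{Review on the collision problem}

For $\lambda=0$, \eqref{BBM} is the integrable KdV equation, which has pure multi-solitons of arbitrary speeds \cite{Hi}. For $\lambda>0$, numerical simulations show a small residue after the collision \cite{ABM,BPS}. Moreover, \eqref{std} fails the Painlev\'e test \cite{MO}, and the KdV multi-solitons do not continue analytically into a family of multi-solitons of \eqref{std} \cite{BS}. These facts do not exclude an elastic collision at a given pair of speeds.

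\medskip

Inelasticity has been proved in two perturbative regimes. Martel, Merle and Mizumachi \cite{MMM} treated speeds $c_1>c_2>1$ with $c_2-1<\epsilon(c_1)$. Martel and Merle \cite{MM} treated nearly equal speeds, following their work \cite{MM4} on the quartic gKdV equation (see also \cite{PV} for the Zakharov--Kuznetsov equation). Let $U$ be the ingoing $2$-soliton with speeds $\pm\mu_0$, for $\mu_0>0$ small. By \cite[Theorem 1]{MM}, there are functions $\mu_j(t)$, $y_j(t)$ such that
\begin{equation}\label{defw}
w(t)=U(t)-Q_{\mu_1(t)}(\cdot-y_1(t))-Q_{\mu_2(t)}(\cdot-y_2(t))
\end{equation}
is small for all time and tends to $0$ in $H^1(x>-\frac{99}{100}t)$ as $t\to+\infty$. The limits $\mu_j^+=\lim_{+\infty}\mu_j$ exist. For large $t$, the bounds obtained there (see also \cite[Section 4.2 and Proposition 5.1]{MM}) are
\begin{equation}\label{gap}
c\,\mu_0^3|\ln\mu_0|\le\|w(t)\|_{H^1}\le C\mu_0^{5/2}|\ln\mu_0|^C,\qquad
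c\,\mu_0^5|\ln\mu_0|^2\le|\mu_j^+|-\mu_0\le C\mu_0^4|\ln\mu_0|^C .
\end{equation}
The gap between the powers of $\mu_0$ is stated in \cite{MM} as an open problem.

\medskip

For the quartic gKdV equation, Martel and Merle \cite{MMnon} later excluded pure $2$-solitons in the explicit range $\frac34c_1<c_2<c_1$, by comparing the tails of ingoing and outgoing solutions. They conjectured inelasticity for all speeds, and they expect it for general nonintegrable models. Among the obstacles they identify, two are present for \eqref{BBM} as well. The tail created by the interaction has a coefficient which must be shown to be nonzero. Moreover, when $c_2$ is small, this tail is hidden by that of the slow soliton.

\subsection{Main results}

The first result removes all restrictions on the speeds.

\begin{theorem}[Inelasticity for all speeds]\label{TH1}
Let $\lambda\in(0,1)$, and let $u$ be an ingoing $2$-soliton of \eqref{BBM} with arbitrary distinct speeds. Then $u$ is not an outgoing $N$-soliton for any $N\ge1$.

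In particular, for all $c_1>c_2>1$, equation \eqref{std} has no pure $2$-soliton with speeds $c_1,c_2$.
\end{theorem}

The second result replaces \eqref{gap} by asymptotic formulas.

\begin{theorem}[Exact defect for nearly equal speeds]\label{TH2}
Let $\lambda\in(0,1)$. For $\mu_0>0$ small enough, the function $w$ in \eqref{defw} satisfies, for all sufficiently large $t$,
\begin{equation}\label{th2a}
\|w(t)\|_{H^1}=\frac{16\sqrt{15}}{25}\,\lambda^2\mu_0^{5/2}|\ln\mu_0|\,\Big(1+O\big(|\ln\mu_0|^{-1}\big)\Big).
\end{equation}
Moreover, both $\mu_1^+-\mu_0$ and $-\mu_2^+-\mu_0$ are of the form
\begin{equation}\label{th2b}
\frac{128\,\lambda^4}{25\,(15+10\lambda-\lambda^2)}\,\mu_0^4|\ln\mu_0|^2\,\Big(1+O\big(|\ln\mu_0|^{-1}\big)\Big).
\end{equation}
The implicit constants depend only on $\lambda$.
\end{theorem}

\noindent\emph{Comments on the results:}

\medskip

1. In Theorem \ref{TH1}, the number, the speeds and the trajectories of the outgoing solitons are not prescribed, and no rate of convergence is assumed. The statement is false for $\lambda=0$.

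\medskip

2. The proof of Theorem \ref{TH1} is independent of the collision analysis of \cite{MM,MMM}. The proof of Theorem \ref{TH2} starts from results of \cite{MM}, which are stated in Section \ref{s:recall}.

\medskip

3. For general speeds, Theorem \ref{TH1} does not describe the solution after the collision. That question is left open, as is the case of three or more ingoing solitons.

\subsection{Strategy of the proofs}

(1) Suppose that an ingoing $2$-soliton is also outgoing. Three conservation laws force the outgoing speeds to be the ingoing ones (Section 2). As $t\to+\infty$, the first correction near the fast soliton has the form $e^{-\sigma t}Z(x)$, where $Z$ solves a linear ODE of third order (Section 3). At $x=+\infty$, this ODE has two decaying modes: the tail $e^{-\kappa x}$ of the slow soliton, and a second mode $e^{-\gamma x}$. This starting point follows \cite{MMnon}, and so does the use of three conservation laws.

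\medskip

(2) In Section 4, we show that the second mode is absent if the solution is ingoing. When $\gamma\ge\kappa$, a comparison of decay rates does not detect it. We use instead an analytic continuation in the Fourier variable, which works in all cases.

\medskip

(3) We then show that the second mode is always present. The function $Z$ is continued to the pole $x=i\pi$ of $Q$. The absence of the second mode, combined with a positivity property on the line $\im x=\pi$, forces $Z$ to be single-valued there. This is prevented by logarithmic terms of size $\lambda^2\sigma^2$. Such terms are familiar from the Painlev\'e test \cite{MO}; the point here is to relate them to the collision.

\medskip

(4) The approximate solution of \cite{MM} has a constant tail on the left, which is cut off. In Section 5, we replace it by a freely travelling wave, and an energy estimate shows that the error becomes much smaller than this wave. Monotonicity properties of the mass then identify the wave with the final defect.

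\section{Preliminaries}

\subsection{Linear estimates}

We fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $\RR_-$ and $\chi=1$ on $[\frac12,\infty)$. We denote the $L^2$ scalar product by $(\cdot,\cdot)$, and set
$$\cB=1-\lambda\px^2,\qquad \cK=\px\cB^{-1},\qquad \cA_0=\cK(1-\px^2)=\tfrac1\lambda\px-\tfrac{1-\lambda}\lambda\cK .$$
Then \eqref{BBM} reads $u_t=\cA_0u-\cK(u^2)$. For $|a|\le1$, let $\|g\|_{L^2_a}=\|e^{ax}g\|_{L^2}$ and $\|g\|_{H^1_a}=\|e^{ax}g\|_{H^1}$. The operators $\cK$ and $\cB^{-1}$ are bounded from $L^2_a$ to $H^1_a$. With $\hat g(k)=\int e^{kx}g(x)\,dx$, we have
$$\widehat{\cA_0g}(k)=-f(k)\hat g(k),\qquad f(k)=\frac{k(1-k^2)}{1-\lambda k^2}.$$
For $k=a+i\xi$, a direct computation gives
\begin{equation}\label{ref}
\re f(k)=\frac a\lambda\Big(1-(1-\lambda)\frac{1-\lambda|k|^2}{(1-\lambda a^2+\lambda\xi^2)^2+4\lambda^2a^2\xi^2}\Big).
\end{equation}
Hence $0\le f(a)\le\re f(k)\le Ca$ for $0\le a\le1$. Since $f$ is odd, $e^{t\cA_0}$ is a contraction on $H^1_{-a}$ for $t\le0$ and $0\le a\le1$.

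\begin{lemma}\label{conn}
Let $0<b\le1$ and $\beta>\max_{[0,b]}f$. Then $\Omega=\{k:\ 0<\re k<b,\ \re f(k)<\beta\}$ is connected.
\end{lemma}

\begin{proof}
The set $\Omega$ contains the segment $(0,b)$ and a thin strip $0<\re k<\epsilon$. Let $z=\sqrt\lambda\,k$. Where $|z|\le1$, $\re f$ is increasing in $|\im k|$ by \eqref{ref}. Where $|z|\ge1$, we have $|\im z|\ge1-\re z>0$, so that $\re(1-z)^{-2}\le0$, and also $|1+z|\ge1$. Therefore
$$\lambda\re f'(k)=1-\tfrac{1-\lambda}2\re\big[(1-z)^{-2}+(1+z)^{-2}\big]>0 .$$
From any point of $\Omega$, we can thus move to the left inside $\Omega$ until we reach the thin strip or the disc $|z|\le1$, and then move vertically to the segment.
\end{proof}

Let $L_\mu=-(1+\lambda\mu)\px^2+1+\mu-2Q_\mu$, so that $L_\mu Q_\mu'=0$. We recall from \cite{We} (see also \cite[Claim A.1]{MM}) that for every $\mu>-1$ there are $c,C>0$ such that
\begin{equation}\label{coer}
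(L_\mu g,g)\ge c\|g\|_{H^1}^2-C(g,\cB Q_\mu)^2-C(g,\cB Q_\mu')^2 .
\end{equation}
In the frame of the soliton $Q_\mu$, the linearized equation is $\zeta_t=\cK L_\mu\zeta$. It conserves $(L_\mu\zeta,\zeta)$ and $(\zeta,\cB Q_\mu)$. Write $\zeta=\zeta^\perp+a(t)Q_\mu'$ with $(\zeta^\perp,\cB Q_\mu')=0$. Then $\zeta^\perp$ is bounded in $H^1$ by \eqref{coer}, and $|\dot a|\le C\|\zeta^\perp\|_{H^1}$. Therefore
\begin{equation}\label{group}
\|e^{t\cK L_\mu}\|_{H^1\to H^1}\le C(1+|t|),\qquad t\in\RR .
\end{equation}

\subsection{Monotonicity and rigidity of the speeds}

The next two lemmas are variants of results in \cite{Di,Mi,DiMa,Ma}. They are proved in Appendix \ref{app}. Let $\psi(x)=\frac2\pi\arctan(e^x)$.

\begin{lemma}[Almost monotonicity of the mass]\label{mono}
Let $m>-1$ and $A>0$. There are $\nu,\delta,C>0$ with the following property. If $\|u(t)\|_{H^1}\le A$ and $|u(t,x)|\le\delta$ for $|x-mt|\le\ell$, then
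$$\frac d{dt}\int\psi(\nu(x-mt))\,(u^2+\lambda u_x^2)\le Ce^{-\nu\ell}.$$
\end{lemma}

\begin{lemma}[Exponential convergence]\label{expo}
If $u$ satisfies \eqref{out}, there are $x_j\in\RR$ and $C,\delta>0$ such that
$\|u(t)-\sum_jQ_{\mu_j}(\cdot-\mu_jt-x_j)\|_{H^1}\le Ce^{-\delta t}$ for $t\ge0$.
\end{lemma}

\begin{proposition}[Rigidity of the speeds]\label{rigid}
If an ingoing $2$-soliton is an outgoing $N$-soliton, then $N=2$ and the speeds at $\pm\infty$ coincide.
\end{proposition}

\begin{proof}
Let $\mu_j^\pm$ be the speeds at $\pm\infty$, and set $I(\mu)=\int Q_\mu$, $M(\mu)=M(Q_\mu)$, $\cE(\mu)=\cE(Q_\mu)$. We claim that
\begin{equation}\label{three}
\sum_jF(\mu_j^+)=\sum_jF(\mu_j^-)\qquad\text{for }F=M,\ \cE,\ I .
\end{equation}
For $M$ and $\cE$, this follows from the conservation laws. For $I$, let $R_j$ be the outgoing solitons of Lemma \ref{expo}, $\eta=u-\sum R_j$ and $\cN=u^2-\sum R_j^2$. Then $\|\cN(t)\|_{L^1\cap L^2}$ decays exponentially, and $\eta(0)=\int_0^\infty e^{-t\cA_0}\cK\cN(t)\,dt$. So the Fourier transform of $\eta(0)$ is continuous and vanishes at the origin. The Fourier transform of $u(0)$ is therefore continuous, with value $\sum I(\mu_j^+)$ at the origin. The same holds with $\mu_j^-$, and \eqref{three} follows.

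With $c=(1+\lambda\mu)/(1-\lambda)$, explicit computations give $\cE'=-\mu M'$ and
\begin{equation}\label{Mprime}
M'(\mu)=\tfrac35(1-\lambda)^2(1+\mu)^{\frac12}(1+\lambda\mu)^{-\frac32}(24c^2-8c-1)>0,
\end{equation}
$$G(\mu):=\frac{I'(\mu)}{M'(\mu)}=\frac{5\lambda}{1-\lambda}\,\frac{c\,(2c-1)}{(c-1)(24c^2-8c-1)} .$$
As a function of $c$, $G$ vanishes at infinity. Its poles $\frac{2\pm\sqrt{10}}{12}$ and $1$ interlace with its zeros $0$ and $\frac12$, so its three residues are positive. Hence $G$ is strictly convex on $\mu>-1$.

Let $n^\pm(\mu)=\#\{j:\mu_j^\pm>\mu\}$ and $\Delta=n^+-n^-$. Since $I$, $M$, $\cE$ vanish at $\mu=-1$, \eqref{three} means that $\Delta$ is orthogonal to $1$, $\mu$ and $G$ for the measure $M'(\mu)\,d\mu$ on $(-1,\infty)$.

Suppose that $\Delta\ne0$. Then $\Delta$ takes negative values; let $a<b$ be the infimum and the supremum of the set $\{\Delta<0\}$. The functions $n^\pm$ are nonincreasing with integer values, so a sign pattern $(-,+,-)$ for $\Delta$ would force $n^-\ge3$ somewhere. Thus $\Delta\le0$ on $(a,b)$ and $\Delta\ge0$ outside $[a,b]$. If $a=-1$, then $(\mu-b)\Delta\ge0$. If $a>-1$, then $(G-\ell)\Delta\ge0$, where $\ell$ is the affine function which agrees with $G$ at $a$ and $b$. In both cases the orthogonality is contradicted.
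\end{proof}

\section{Expansion of an outgoing $2$-soliton}

Choosing $\lambda=1-1/c_1$ in \eqref{chv}, we may assume in Theorem \ref{TH1} that the speeds are $0$ and $-d$, with $0<d<1$. Set
$$R(t,x)=Q_{-d}(x+dt),\qquad \kappa=\sqrt{\frac{1-d}{1-\lambda d}}\in(0,1),\qquad \sigma=\kappa d=f(\kappa),$$
and let $n_0\ge1$ be the largest integer such that $n_0\kappa<1$. Thus $n_0\sigma<d\le(n_0+1)\sigma$. Let
$$\rho_n(x)=6(1-d)(-1)^{n-1}n\,e^{-n\kappa x}.$$
From the explicit form of $Q$, for every integer $m\ge0$ and every $\theta\in[m\kappa,(m+1)\kappa]$,
\begin{equation}\label{Rexp}
\Big|R(t,x)-\sum_{n=1}^me^{-n\sigma t}\rho_n(x)\Big|\le Ce^{-\theta(x+dt)}\qquad\text{for all }t,x\in\RR .
\end{equation}

\begin{proposition}\label{PRout}
Let $u$ be a solution such that $\eta=u-Q-R\to0$ in $H^1$ as $t\to+\infty$, and let $\cN=u^2-Q^2-R^2$.
\begin{itemize}
\item[\rm(i)] Expansion. There are $a_1\in(0,\kappa)$ and functions $Z_n$, $\cN_n$, $1\le n\le n_0$, with $Z_n\in H^1_a$ and $\cN_n\in L^2_a$ for all $a\in(n\kappa-1,a_1]$, such that for all $\beta<d$ and $t\ge0$,
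$$\Big\|\eta(t)-\sum_{n=1}^{n_0}e^{-n\sigma t}Z_n\Big\|_{H^1}+\Big\|\cN(t)-\sum_{n=1}^{n_0}e^{-n\sigma t}\cN_n\Big\|_{L^2}\le C_\beta e^{-\beta t}.$$
\item[\rm(ii)] First profile. The function $Z=Z_1+\rho_1$ solves
\begin{equation}\label{ODE}
Z'''+\lambda\sigma Z''-Z'-\sigma Z+2(QZ)'=0 .
\end{equation}
\item[\rm(iii)] Decay on the left. For every $b\in(0,1)$ and all large $t$, $u(t)-R(t)\in H^1_{-b}$.
\end{itemize}
\end{proposition}

\begin{proof}
We have $\eta_t=\cA_0\eta-\cK\cN$ and $\cN=2QR+2(Q+R)\eta+\eta^2$.

\medskip

\emph{Step 1. Profiles.} We define $Z_n$ by induction on $n$ through
\begin{equation}\label{Zn}
(\cA_0+n\sigma)Z_n=\cK\cN_n,\qquad \cN_n=2QZ_n+2Q\rho_n+\sum_{\substack{i+j=n\\ i,j\ge1}}(2\rho_iZ_j+Z_iZ_j).
\end{equation}
Choose $a_1\in(0,\kappa)$ such that $\re f(k)\le\sigma/2$ for $-1\le\re k\le a_1$. Assume that $Z_j$ has the stated decay for $j<n$. Then $\cN_n-2QZ_n$ is known and belongs to $L^2_a$ for $a\in(n\kappa-1,a_1]$, in particular for $a=0$. By \eqref{group}, $-n\sigma$ is in the resolvent set of $\cK L_0=\cA_0-2\cK Q$. So \eqref{Zn} has a solution $Z_n\in H^1$, and $\cN_n\in L^2_a$ for the same values of $a$. Since $(n\sigma-f)^{-1}$ is holomorphic and bounded for $-1\le\re k\le a_1$, \eqref{Zn} gives $Z_n\in H^1_a$.

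Applying $\cB$ to \eqref{Zn} with $n=1$, and using $f(\kappa)=\sigma$, we obtain (ii).

\medskip

\emph{Step 2. Error term.} It suffices to consider $\beta\in(n_0\sigma,d)$. Let $\eta_*=\sum_ne^{-n\sigma t}Z_n$ and
$$S_*=2QR+2(Q+R)\eta_*+\eta_*^2-\sum_ne^{-n\sigma t}\cN_n .$$
Set $Z_0=Q$. For $0\le j\le n_0$, apply \eqref{Rexp} with $m=n_0-j$ and $\theta=\beta/d-j\kappa$:
$$e^{-j\sigma t}|Z_j|\,\Big|R-\sum_{i=1}^{n_0-j}e^{-i\sigma t}\rho_i\Big|\le Ce^{-\beta t}e^{-\theta x}|Z_j| .$$
Here $e^{-\theta x}Z_j\in L^2$, because $0<\theta<1-j\kappa$. The other terms of $S_*$ are $e^{-(i+j)\sigma t}Z_iZ_j$ with $i,j\ge1$ and $i+j>n_0$. Hence $\|S_*(t)\|_{L^2}\le Ce^{-\beta t}$.

\medskip

\emph{Step 3. Remainder.} The function $r=\eta-\eta_*$ solves
$$r_t=\cA_0r-\cK\big(2(Q+R)r+(\eta+\eta_*)r+S_*\big),$$
and $\|r(t)\|_{H^1}\le Ce^{-\delta t}$ for some $\delta>0$, by Lemma \ref{expo}. Let $\phi=\chi(\frac x{dt}+\frac34)$. As $t\to+\infty$, the functions $\phi R$, $(1-\phi)Q$ and $\eta+\eta_*$ tend to $0$ in $L^\infty$. The first two derivatives of $\phi$ are $O(1/t)$, and so is the norm of $[\cK,\phi]:L^2\to H^1$.

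Thus $\phi r$ and $(1-\phi)r$ solve the linearized equations around $Q$ and $R$ respectively, with source terms bounded in $H^1$ by $o(1)\|r\|_{H^1}+Ce^{-\beta t}$. We apply Duhamel's formula from $+\infty$ and \eqref{group}. For any $\epsilon>0$ and all $t\ge t_\epsilon$, we obtain
$$\|r(t)\|_{H^1}\le Ce^{-\beta t}+\epsilon\int_t^\infty(1+\tau-t)\|r(\tau)\|_{H^1}\,d\tau .$$
For $\epsilon$ small, the positive integral operator on the right has norm at most $\frac12$ on both $e^{-\delta t}L^\infty$ and $e^{-\beta t}L^\infty$. Iterating the inequality gives $\|r(t)\|_{H^1}\le Ce^{-\beta t}$. The expansion of $\cN$ follows from Step 2, and (i) is proved.

\medskip

\emph{Step 4. Proof of (iii).} Fix $\beta\in(n_0\sigma,d)$ and $\epsilon\in(0,d)$ such that $\beta-\epsilon>b(d+\epsilon)$. Let $J_t=\{x:|x+dt|\le\epsilon t\}$. By (i) and $Z_n\in L^2_{n\kappa-\beta/d}$, we have $\|\eta(t)\|_{L^2(J_t)}\le Ce^{-(\beta-\epsilon)t}$. Write $\cN=q\eta+S$, where
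$$q=\eta+2R\,\mathbf 1_{\RR\setminus J_t},\qquad S=2QR+2Q\eta+2R\eta\,\mathbf 1_{J_t}.$$
Then $\|q(t)\|_{L^\infty}$ and $\|S(t)\|_{L^2\cap L^2_{-b}}$ decay exponentially. For the term $QR$, this follows from \eqref{Rexp} with $m=0$ and $0<\theta<\min(\kappa,1-b)$.

Given $q$ and $S$, the function $\eta$ solves the linear equation
$$\eta(t)=\int_t^\infty e^{(t-\tau)\cA_0}\cK(q\eta+S)(\tau)\,d\tau .$$
For $T$ large, the right-hand side is a contraction both on $L^\infty([T,\infty),H^1)$ and on $L^\infty([T,\infty),H^1\cap H^1_{-b})$. The two fixed points coincide, so $\eta(t)\in H^1_{-b}$. Since $Q\in H^1_{-b}$, (iii) follows.
\end{proof}

\section{Nonexistence of a pure $2$-soliton}

The characteristic polynomial of \eqref{ODE} at infinity is
$$P(k)=k^3+\lambda\sigma k^2-k-\sigma=(1-\lambda k^2)(f(-k)-\sigma).$$
It vanishes at $-\kappa$ and is negative at $-1$, $0$ and $1$. Its roots are therefore
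$$-\kappa,\ -\gamma\in(-1,0)\qquad\text{and}\qquad p>1,$$
where $\gamma=\kappa$ is possible. Theorem \ref{TH1} follows from the next two propositions.

\begin{proposition}[Absence of the second mode]\label{PRtail}
In Proposition \ref{PRout}, suppose that $u$ is also an ingoing $2$-soliton with speeds $0$ and $-d$. Then there are $b\in(\gamma,1)$ and $A_+\in\RR$ such that $Z-A_+e^{-\kappa x}\in L^2_b(\RR_+)$.
\end{proposition}

\begin{proposition}[Presence of the second mode]\label{PRode}
Let $Z$ be a solution of \eqref{ODE} such that, for some constants $A_\pm$ and $b\in(\gamma,1)$,
$$Z-A_-e^{-\kappa x}\in L^2(\RR_-),\qquad Z-A_+e^{-\kappa x}\in L^2_b(\RR_+).$$
Then $Z\equiv0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{TH1}]
Suppose that $u$ is also outgoing. By Proposition \ref{rigid} and Lemma~\ref{expo}, after a translation in $t$ and $x$, $u$ satisfies the assumptions of Proposition \ref{PRtail}. Since $Z-\rho_1=Z_1\in L^2$, Proposition \ref{PRode} gives $Z\equiv0$. Then $\rho_1\in L^2$, which is false.
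\end{proof}

\subsection{Proof of Proposition \ref{PRtail}}

We first check that $f<d$ on $[0,\gamma]$. On $[0,\min(\kappa,\gamma)]$, we have $f\le\sigma<d$. On $[\kappa,1)$, the function $f(k)/k$ decreases from the value $d$, so that $f(k)\le kd<d$. We may therefore fix $b_0\in(\gamma,1)$ and $\beta_0$ such that
$$\max\Big(n_0\sigma,\ \max_{[0,b_0]}f\Big)<\beta_0<d .$$
For a Banach space $X$ of functions of $x$, we write $g\in\Exp(X)$ if there are $g_n\in X$ and $\beta>\beta_0$ such that
$$\Big\|g(t)-\sum_{n=1}^{n_0}e^{-n\sigma t}g_n\Big\|_X\le Ce^{-\beta t},\qquad t\ge0 .$$
The coefficients $g_n$ are unique and do not depend on $X$. Since $(n_0+1)\sigma>\beta_0$, bounded bilinear maps preserve such expansions.

\begin{lemma}[Gain of spatial decay]\label{gain}
Let $0<a<b\le b_0$, and let $v\in C([0,\infty),H^1\cap H^1_b)$ solve $v_t=\cA_0v+F$. If $v\in\Exp(H^1\cap H^1_a)$ and $F\in\Exp(H^1\cap H^1_b)$, then $v\in\Exp(H^1_{b'})$ for every $b'\in(0,b)$.
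\end{lemma}

\begin{proof}
Write $F=\sum e^{-n\sigma t}F_n+G$, where $\|G(t)\|_{H^1\cap H^1_b}\le Ce^{-\beta t}$ and $\beta>\beta_0$. In the strip $0<\re k<b$, the function
$$\hat r(t,k):=\hat v(t,k)-\sum_{n=1}^{n_0}e^{-n\sigma t}\frac{\hat F_n(k)}{f(k)-n\sigma}$$
is meromorphic in $k$ and satisfies $\partial_t\hat r=-f\hat r+\hat G$. If $0<\re k<a$ and $\re f(k)<\sigma$, then $e^{f(k)t}\hat r(t,k)\to0$ as $t\to+\infty$, and hence
\begin{equation}\label{back}
\hat r(t,k)=-\int_t^\infty e^{f(k)(\tau-t)}\hat G(\tau,k)\,d\tau .
\end{equation}
The right-hand side is holomorphic in the set $\Omega$ of Lemma \ref{conn}. Since $\Omega$ is connected, \eqref{back} holds in all of $\Omega$.

Every zero of $f-n\sigma$ in the strip lies in $\Omega$, and different values of $n$ give different zeros. Consequently, each quotient $\hat F_n/(f-n\sigma)$ is holomorphic in the strip. Since $|f(k)|\to\infty$ as $|\im k|\to\infty$, its restriction to the line $\re k=b'$ is the transform of a function $v_n\in H^1_{b'}$.

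Fix $\beta'\in(\beta_0,\beta)$, and let $\re k=b'$. Where $\re f(k)\le\beta'$, we use \eqref{back}. Where $\re f(k)>\beta'$, we integrate forward in time:
$$|\hat r(t,k)|\le e^{-\beta't}|\hat r(0,k)|+\int_0^te^{-\beta'(t-\tau)}|\hat G(\tau,k)|\,d\tau .$$
By Minkowski's inequality and Plancherel's identity, $\|v(t)-\sum e^{-n\sigma t}v_n\|_{H^1_{b'}}\le Ce^{-\beta't}$.
\end{proof}

We now prove Proposition \ref{PRtail}. Let $\tilde R=Q_{-d}(x+dt-x_0)$ be the slow ingoing soliton given by Lemma \ref{expo}, and let $z=u-\tilde R$. Proposition \ref{PRout} (iii), applied to a translate of $u(-t,-x)$, shows that $z(t)\in H^1_{b_0}$ for $t$ near $-\infty$. Moreover, $z$ solves $z_t=\cA_0z-\cK((u+\tilde R)z)$, a linear equation with a bounded coefficient. Hence $z\in C([0,\infty),H^1_{b_0})$ and $\|z(t)\|_{H^1_{b_0}}\le Ce^{Ct}$. Set
$$\bar R=(1-\chi)R+\chi\tilde R,\qquad v=u-Q-\bar R=\eta+\chi(R-\tilde R).$$
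Since $v=z-Q$ for $x\ge1$, we also have $v\in C([0,\infty),H^1\cap H^1_{b_0})$ and $\|v(t)\|_{H^1_{b_0}}\le Ce^{Ct}$.

By Proposition \ref{PRout} (i) and the expansions of $R$ and $\tilde R$ for $x\ge0$, we have $v\in\Exp(H^1)$, with coefficients $v_n\in H^1\cap H^1_{a_1}$. The first coefficient satisfies
\begin{equation}\label{v1}
v_1=Z-A_+e^{-\kappa x}\quad\text{for }x\ge1,\qquad A_+=6(1-d)e^{\kappa x_0}.
\end{equation}
We interpolate the $H^1$ bound on the remainder with its bound $Ce^{Ct}$ in $H^1_{\min(a_1,b_0)}$. This gives $v\in\Exp(H^1\cap H^1_{a_2})$ for some small $a_2\in(0,\min(a_1,b_0))$.

Next, $v$ solves $v_t=\cA_0v+F$, where
$$F=-\cB^{-1}\cS(\bar R)-\cK\bar\cN,\qquad \bar\cN=2Q\bar R+(2Q+2\bar R+v)v .$$
The function $\cS(\bar R)$ is supported in $[0,1]$ and belongs to $\Exp(L^2)$. On $\RR_-$, we have $\bar\cN=\cN$, which belongs to $\Exp(L^2)$. On $\RR_+$, both $\bar R$ and $v$ belong to $\Exp(e^{-a_2x}L^\infty)$.

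It follows that if $v\in\Exp(H^1\cap H^1_a)$ with $a_2\le a<b_0$, then $F\in\Exp(H^1\cap H^1_b)$ for $b=\min(a+a_2,b_0)$. By Lemma \ref{gain}, $v\in\Exp(H^1_{b'})$ for all $b'\in(0,b)$. After finitely many steps, we reach an exponent $b'\in(\gamma,b_0)$. Then $v_1\in H^1_{b'}$, and \eqref{v1} concludes the proof. \qed

\subsection{Proof of Proposition \ref{PRode}}

Let $W=\sigma^{-1}(Z''+\lambda\sigma Z'-Z+2QZ)$. Then $W'=Z$ and
\begin{equation}\label{W}
W'''+\lambda\sigma W''=(1-2Q)W'+\sigma W .
\end{equation}
The function $Q$ is meromorphic and $2\pi i$-periodic, with poles at $i\pi+2\pi i\mathbb Z$. So $W$ extends holomorphically to the simply connected domain $\mathbb C\setminus\{iy:y\in\RR,\ |y|\ge\pi\}$. We use the Frobenius method at regular singular points \cite[Chapter 4]{CL}. Let $q=e^{-2\pi i\kappa}$.

\medskip

\emph{Step 1. Behavior at $\pm\infty$.} In the variables $e^{\mp x}$, the points $x=\pm\infty$ are regular singular. At each end there is a basis of solutions which behave, together with their derivatives, like $e^{-\kappa x}$, $e^{-\gamma x}$ and $e^{px}$. If $\gamma=\kappa$, the second one is replaced by $xe^{-\kappa x}$.

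Since $P(-\kappa-n)\ne0$ for $n\ge1$, there is a solution $W_+=e^{-\kappa x}(1+\sum_{n\ge1}c_ne^{-nx})$ in $\re x>0$. For a suitable constant $c$, the assumption at $+\infty$ gives $(W-cW_+)'\in L^2_b(\RR_+)$. Since $b>\gamma$, $W$ is a multiple of $W_+$. Thus
\begin{equation}\label{right}
W(x+2\pi i)=qW(x)\quad\text{for }\re x>0,\qquad \lim_{\xi\to+\infty}W(i\pi+\xi)=0 .
\end{equation}
In $\re x<0$, there are solutions
$$W_p=e^{px}\Big(1+\sum_{n\ge1}c_n'e^{nx}\Big),\qquad W_-=e^{-\kappa x}\Big(1+\sum_{n\ge1}c_n''e^{nx}\Big)+c_0\,xW_p,$$
with real coefficients, and with $c_0=0$ unless $p+\kappa$ is an integer. By the assumption at $-\infty$, $W$ is a linear combination of $W_-$ and $W_p$. Hence, for some $c_*\in\mathbb C$,
\begin{equation}\label{left}
W(x+2\pi i)-qW(x)=c_*W_p(x)\quad\text{for }\re x<0 .
\end{equation}

\emph{Step 2. Positivity on the line $\im x=\pi$.} For $x=i\pi+\xi$, equation \eqref{W} reads
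\begin{equation}\label{line}
(e^{\lambda\sigma\xi}g'')'=e^{\lambda\sigma\xi}(\omega g'+\sigma g),\qquad \omega(\xi)=1+\frac3{\sinh^2(\xi/2)}=\frac{12}{\xi^2}+\sum_{j\ge1}\omega_j\xi^{2j},
\end{equation}
where the series converges near $\xi=0$. Let $g$ be a real solution on $\RR_-$ or on $\RR_+$. If $g$, $g'$ and $g''$ are positive at some point, then by \eqref{line} they remain positive to the right of it.

This applies to $g(\xi)=e^{-i\pi p}W_p(i\pi+\xi)$ on $\RR_-$, since $g$ behaves like $e^{p\xi}$ at $-\infty$. As $g'$ is positive and increasing, and $\omega$ is not integrable at $0$, we obtain
\begin{equation}\label{blow}
|W_p''(i\pi+\xi)|\to+\infty\qquad\text{as }\xi\to0^- .
\end{equation}

\emph{Step 3. The function $W$ is single-valued near $i\pi$.} The point $\xi=0$ is a regular singular point of \eqref{line}, with indicial polynomial $n(n+2)(n-5)$. So every local solution has the form
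\begin{equation}\label{loc}
\xi^{-2}g_0(\xi)+g_1(\xi)\log\xi+\xi^5g_2(\xi)\log^2\xi ,
\end{equation}
with $g_0,g_1,g_2$ holomorphic near $0$. In particular, the difference of two branches of a solution has a bounded second derivative as $\xi\to0^-$.

Consider a small disc centered at $i\pi$. The solution $W(x)$ is holomorphic in this disc slit upwards, and the solution $qW(x-2\pi i)$ is holomorphic in this disc slit downwards. By \eqref{right}, they coincide in the right half-disc. In the left half-disc, they are therefore two branches of the same solution, and by \eqref{left} their difference is $c_*e^{-2\pi ip}W_p(x)$. By \eqref{blow}, $c_*=0$. So the two branches coincide, and $W$ has a Laurent expansion $W(i\pi+\xi)=\sum_{n\ge-2}w_n\xi^n$.

\medskip

\emph{Step 4. Conclusion.} By \eqref{line}, the coefficients satisfy
$$n(n+2)(n-5)\,w_n=-\lambda\sigma(n-1)(n-2)\,w_{n-1}+\sigma w_{n-3}+\sum_{j\ge1}\omega_j(n-2j-2)\,w_{n-2j-2}.$$
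For $n=-1$ and $n=0$, we get $w_{-1}=-\lambda\sigma w_{-2}$ and $0=2\lambda^2\sigma^2w_{-2}$. Since $\lambda>0$, $w_{-2}=w_{-1}=0$. For $n=1,\dots,5$, we then get successively
$$w_1=w_2=0,\qquad w_3=-\frac\sigma{30}w_0,\qquad w_4=\frac{\lambda\sigma}4w_3,\qquad 0=\frac{\lambda^2\sigma^3}{10}w_0 .$$
Hence $w_n=0$ for all $n<5$. If $w_5\neq0$, then $g(\xi)=W(i\pi+\xi)/w_5=\xi^5+\cdots$ is real, and $g$, $g'$, $g''$ are positive for small $\xi>0$. By Step 2, $g$ is positive and increasing on $\RR_+$, which contradicts \eqref{right}. Thus $w_5=0$, and the recursion gives $W\equiv0$. Hence $Z\equiv0$. \qed

\section{Exact size of the defect for nearly equal speeds}

\subsection{Description of the collision}\label{s:recall}

The notation of this section follows \cite{MM} and is independent of Sections 3 and 4. Let
$$D=15+10\lambda-\lambda^2,\qquad \alpha=\frac{240}D,\qquad Y_0=\Big|\ln\frac{\mu_0^2}\alpha\Big|,\qquad Y(t)=Y_0+2\ln\cosh(\mu_0t).$$
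We write $O^*(\mu_0^s)$ for a quantity bounded by $CY_0^C\mu_0^s$. Define $T>0$ by $Y(T)=K_0Y_0$, where $K_0$ is a fixed large constant. (In \cite{MM}, $K_0=400\rho^{-2}$ with $\rho$ any sufficiently small number.) Then
$$\tfrac12(K_0-1)Y_0\le\mu_0T\le K_0Y_0 .$$
We translate $U$ in $t$ and $x$ so that its solitons are asymptotically located at $\pm\frac12Y(t)$ as $t\to-\infty$. We use the following results of \cite{MM}.

\medskip

\noindent(A) \emph{Approximate solution} (Propositions 2.1 and 2.2). For $\Gamma=(\mu_1,\mu_2,y_1,y_2)$, let $y=y_1-y_2$ and $R_j=Q_{\mu_j}(x-y_j)$. The approximate solution is $V=\chi(e^{-Y_0/2}x+1)\,V_0$, where
\begin{align*}
V_0={}&R_1+R_2+\theta_0(\mu_1-\mu_2)\,x\,Q(x-y_1)Q(x-y_2)\\
&+e^{-y}\sum_{j=1,2}\big(A_j+\mu_jyB_j+\mu_jD_j\big)(x-y_j).
\end{align*}
Here $\theta_0$ is a constant, and $A_j$, $B_j$, $D_j$ are smooth bounded functions, all of whose derivatives are $O(e^{-|x|/2})$. The function $A_1+A_2$ vanishes at $\pm\infty$, the functions $B_j$ and $D_j$ vanish at $+\infty$, and
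$$B_1(-\infty)=-B_2(-\infty)=\theta,\qquad |\theta|=288\lambda^2/D .$$
The sign of $\theta$ plays no role below.

\medskip

\noindent(B) \emph{Interaction region} (Lemma 3.1, Proposition 4.1 and the end of Section 4.2). On $[-T,T]$, we have $U=V(\cdot\,;\Gamma(t))+\ep$, where $\Gamma$ is of class $C^1$ and
\begin{gather*}
(\ep,\cB R_j)=(\ep,\cB\px R_j)=0,\qquad \|\ep\|_{H^1}=O^*(\mu_0^{5/2}),\\
y-Y=O^*(\mu_0^{3/2}),\qquad \mu_1-\mu_2-\dot Y=O^*(\mu_0^{5/2}),\qquad y_1+y_2=O^*(\mu_0),\\
|\mu_1+\mu_2|+|\dot\mu_j|+|\dot y_j-\mu_j|=O^*(\mu_0^2).
\end{gather*}
Moreover,
$$\cS(V)=\sum_{j=1,2}\big(m_j\cB\partial_{\mu_j}V-n_j\cB\partial_{y_j}V\big)+E,$$
where $m_j(t)=O^*(\mu_0^4)$, $n_j(t)=O^*(\mu_0^{5/2})$ and $(1+e^{(x-y_1)/2})|E|=O^*(\mu_0^4)$.

\medskip

\noindent(C) \emph{Before the interaction} (Corollary 3). For $K_0$ large,
$$\|U(-T)-Q_{-\mu_0}(\cdot-\tfrac12Y(T))-Q_{\mu_0}(\cdot+\tfrac12Y(T))\|_{H^1}\le\mu_0^{10}.$$

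\noindent(D) \emph{After the interaction} (Theorem 1). For $t\ge T$, the decomposition \eqref{defw} satisfies
$$\|w\|_{H^1}+|\mu_1-\mu_0|+|\mu_2+\mu_0|+|\dot y_j-\mu_j|=O^*(\mu_0^2).$$
As $t\to+\infty$, $\mu_j\to\mu_j^+$ and $w\to0$ in $H^1(x>-\frac{99}{100}t)$.

\subsection{The emitted wave}

Let $\theta'=\frac12(D_1-D_2)(-\infty)$, and define
$$h(s)=\dot Y(s)\big(\theta Y(s)+\theta'\big)e^{-Y(s)},\qquad H=\|h\|_{L^2}^2 .$$
We have $\dot Ye^{-Y}=\frac2\alpha\mu_0^3\tanh(\mu_0s)\cosh^{-2}(\mu_0s)$. Since $2|\theta|/\alpha=\frac{12}5\lambda^2$ and $\int\tanh^2\cosh^{-4}=\frac4{15}$, we find
\begin{equation}\label{H}
H=\frac{192}{125}\lambda^4Y_0^2\mu_0^5\big(1+O(Y_0^{-1})\big),\qquad |h^{(i)}(s)|\le C_iY_0\mu_0^{3+i}e^{-\mu_0|s|}.
\end{equation}

\begin{proposition}\label{PRwave}
We have $\|\ep(T)-h(T+\cdot)\|_{H^1}=O^*(\mu_0^3)$.
\end{proposition}

\begin{proof}
\emph{Step 1. New approximate solution.} Let $L=Y_0^2$, $\chi_L=\chi(x+L+1)$, $\mathbf h(t,x)=h(t+x)$, and
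$$\tilde V=\chi_LV+(1-\chi_L)\mathbf h,\qquad \te=U-\tilde V=\ep+(1-\chi_L)(V-\mathbf h).$$
For $x\le-L$, up to terms which are $O(e^{-|x|/4})$ together with their derivatives, $V_0$ equals
$$\tau(\Gamma)=e^{-y}\big[\theta(\mu_1-\mu_2)y+\mu_1D_1(-\infty)+\mu_2D_2(-\infty)\big].$$
By (B), $\tau(\Gamma(t))=h(t)+O^*(\mu_0^4)$ and $\frac d{dt}\tau(\Gamma(t))=O^*(\mu_0^4)$. With \eqref{H}, this gives
\begin{equation}\label{match}
\px^i\partial_t^j(V-\mathbf h)=O^*(\mu_0^4)\qquad\text{on }[-L-1,-L],\quad i\le2,\ j\le1 .
\end{equation}
It also gives, on $[-T,T]$,
\begin{equation}\label{apriori}
\|\te\|_{H^1}=O^*(\mu_0^{5/2}),\qquad |(\te,\cB R_j)|+|(\te,\cB\px R_j)|\le\mu_0^{10}.
\end{equation}

The function $\cS(\tilde V)-\chi_L\cS(V)-(1-\chi_L)\cS(\mathbf h)$ is supported in $[-L-1,-L]$, and each of its terms contains one of the factors \eqref{match}. Next, $\cS(\mathbf h)=((1-\lambda)h'''+2hh')(t+x)$ is $O^*(\mu_0^{11/2})$ in $L^2$. By (B), $\|\chi_LE\|_{L^2}=O^*(\mu_0^4)$. Finally, by (A), in $H^2(x>-L-1)$ we have $\partial_{\mu_j}V=O(1)$ and $\partial_{y_j}V+\px R_j=O^*(\mu_0^2)$. Therefore
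$$\Big\|\cS(\tilde V)-\sum_jn_j\cB\px R_j\Big\|_{L^2}=O^*(\mu_0^4).$$
Let $R=R_1+R_2$ and $\ell=-\te_{xx}+\te-2R\te$. Using \eqref{apriori} and $\|\tilde V-R\|_{L^\infty}=O^*(\mu_0^2)$, we obtain
\begin{equation}\label{teq}
\te_t=\cK\ell-\sum_jn_j\px R_j+F,\qquad \|F\|_{H^1}=O^*(\mu_0^4).
\end{equation}

\emph{Step 2. Estimates at $t=\pm T$.} For $K_0$ large, the $H^1$ norms of $V-R$ and $(1-\chi_L)V$ at $t=\pm T$ are $O(\mu_0^{10})$. The same holds for $(1-\chi_L)\mathbf h(-T)$ and $\chi_L\mathbf h(T)$, by \eqref{H}. It thus suffices to prove that $\|\te(T)\|_{H^1}=O^*(\mu_0^3)$.

Let $\Gamma^0$ be the parameters appearing in (C). By (B), $\Gamma(-T)-\Gamma^0$ is small. We expand the solitons in (C) around $\Gamma(-T)$ and use the four orthogonality conditions. Their matrix is invertible, because $M'(0)\neq0$, so that
$$|\Gamma(-T)-\Gamma^0|\le C|\Gamma(-T)-\Gamma^0|^2+C\mu_0^{10}.$$
Hence $\|\te(-T)\|_{H^1}\le C\mu_0^{10}$.

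\medskip

\emph{Step 3. Energy estimate.} Let $\Phi=\mu_2+(\mu_1-\mu_2)\chi(\frac x{Y_0}+\frac14)$, and
$$\mathcal F=\int\big(\te_x^2+\te^2-2R\te^2\big)+\int\Phi\,\big(\lambda\te_x^2+\te^2\big).$$
We localize \eqref{coer} around each soliton, as in \cite[Lemma 4]{MMT}, and use \eqref{apriori} and $|\Phi|\le C\mu_0$. This gives $\|\te\|_{H^1}^2\le C(\mathcal F+\mu_0^6)$. Since $y_1$ and $-y_2$ are at least $\frac12Y_0-1$, we have
\begin{equation}\label{Phi}
|\Phi_x|+|\Phi_{xx}|\le C\frac{\mu_0}{Y_0},\qquad \Phi_t=O^*(\mu_0^2),\qquad \|(\Phi-\mu_j)\px R_j\|_{H^2}+\|\Phi_x\px R_j\|_{H^1}\le C\mu_0^{3/2}.
\end{equation}
Set
$$\Xi=\ell+\Phi\te-\lambda(\Phi\te_x)_x=\ell+\cB(\Phi\te)+\lambda(\Phi_x\te)_x .$$
The following computations are justified by the usual regularization. First,
$$\tfrac12\dot{\mathcal F}=(\te_t,\Xi)-\int R_t\te^2+O^*(\mu_0^2)\|\te\|_{H^1}^2 .$$
We insert \eqref{teq}. We have $(\cK\ell,\ell)=0$, and $|(\cK\ell,(\Phi_x\te)_x)|\le C\|\ell\|_{H^{-1}}\|\Phi_x\te\|_{H^1}$ because $\px\cK$ is bounded on $H^{-1}$. Integrating by parts in $(\cK\ell,\cB(\Phi\te))=(\ell_x,\Phi\te)$, we get
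$$(\cK\ell,\Xi)=-\int\Phi R_x\te^2+O\Big(\frac{\mu_0}{Y_0}\Big)\|\te\|_{H^1}^2 .$$
By (B) and \eqref{Phi}, $\|\Phi R_x+R_t\|_{L^\infty}\le C\mu_0^{3/2}$. By $L_\mu Q_\mu'=0$ and \eqref{Phi}, $(\px R_j,\Xi)=O^*(\mu_0^{3/2})\|\te\|_{H^1}$. Finally, $|(F,\Xi)|\le C\|F\|_{H^1}\|\te\|_{H^1}$. Therefore
$$|\dot{\mathcal F}|\le C\frac{\mu_0}{Y_0}\|\te\|_{H^1}^2+O^*(\mu_0^4)\|\te\|_{H^1}.$$
Since $\mu_0T/Y_0\le K_0$, Gronwall's lemma applied to $(\mathcal F+\mu_0^6)^{1/2}$ gives $\|\te\|_{H^1}=O^*(\mu_0^3)$ on $[-T,T]$.
\end{proof}

\subsection{Proof of Theorem \ref{TH2}}

\emph{Step 1. Conservation laws.} We use the notation $M(\mu)$, $\cE(\mu)$ of Section 2. Suppose that $(\mu_1,\mu_2)=(\mu_0,-\mu_0)+O^*(\mu_0^2)$ and that, for some numbers $0\le\mathsf M\le2\mathsf E$,
\begin{equation}\label{cons}
\sum_jM(\mu_j)+\mathsf M=M(\mu_0)+M(-\mu_0),\qquad \sum_j\cE(\mu_j)+\mathsf E=\cE(\mu_0)+\cE(-\mu_0).
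\end{equation}
Let $\delta_1=M(\mu_1)-M(\mu_0)$ and $\delta_2=M(\mu_2)-M(-\mu_0)$. Since $\cE'=-\mu M'$, \eqref{cons} reads
$$\delta_1+\delta_2=-\mathsf M,\qquad \nu_1\delta_1+\nu_2\delta_2=\mathsf E,$$
for some $(\nu_1,\nu_2)=(\mu_0,-\mu_0)+O^*(\mu_0^2)$. By \eqref{Mprime}, $M'(0)=\frac35D$. Solving the system, we find that
\begin{equation}\label{speed}
\mu_1-\mu_0\quad\text{and}\quad-\mu_2-\mu_0\quad\text{are both of the form}\quad\frac{5\,\mathsf E}{6D\mu_0}\big(1+O^*(\mu_0)\big).
\end{equation}

At time $T$, we expand $M(U)$ and $\cE(U)$. The terms linear in $\ep$ vanish by orthogonality, up to $O(\mu_0^{10})$. By Proposition \ref{PRwave} and \eqref{H}, \eqref{cons} holds for $\mu_j(T)$, with $\mathsf M$ and $\mathsf E$ both equal to $H+O^*(\mu_0^{11/2})$.

By (D), the limits $\mathsf M_+=\lim_{+\infty}M(w)$ and $\mathsf E_+=\lim_{+\infty}\cE(w)$ exist, and \eqref{cons} holds for $\mu_j^+$, $\mathsf M_+$, $\mathsf E_+$. Moreover, for $t\ge T$,
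\begin{equation}\label{sand}
M(w)\le\|w\|_{H^1}^2\le\big(1+O^*(\mu_0^2)\big)\cE(w).
\end{equation}

\emph{Step 2. Upper bound.} By (B) and (D), for $t\ge T$ we have $y_1\ge\frac12\mu_0t$ and $-2\mu_0t\le y_2\le-\frac12\mu_0t$. So Lemma \ref{mono} applies with $m=0$ and $\ell=\frac14\mu_0t$. For $K_0$ large with respect to $1/\nu$, the integral of the error term over $[T,\infty)$ is at most $\mu_0^{10}$. We let $t\to+\infty$ and use $(\ep(T),\cB R_1)=0$ to obtain
$$M(\mu_1^+)\le M(\mu_1(T))+CH .$$
Thus $\mu_1^+\le\mu_1(T)+CH$. By \eqref{speed}, applied at $T$ and at $+\infty$, we get $\mathsf E_+\le H+O^*(\mu_0^{11/2})$.

\medskip

\emph{Step 3. Lower bound.} We apply Lemma \ref{mono} with $m=-\frac12$ and $\ell=\frac14t$. Since $M(U)$ is conserved, the quantity
$$\int\big(1-\psi(\nu(x+\tfrac12t))\big)\,(U^2+\lambda U_x^2)$$
decreases by at most $\mu_0^{10}$ on $[T,\infty)$. By (D), it tends to $\mathsf M_+$. At time $T$, it is at least $H-O^*(\mu_0^{11/2})$, by Proposition \ref{PRwave} and because $h(T+\cdot)$ is concentrated in $x<-\frac34T$. Hence $\mathsf M_+\ge H-O^*(\mu_0^{11/2})$.

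\medskip

By Steps 2 and 3 and \eqref{sand}, both $\mathsf E_+$ and $\|w(t)\|_{H^1}^2$, for large $t$, are equal to $H+O^*(\mu_0^{11/2})$. Since $Y_0=2|\ln\mu_0|+O(1)$, \eqref{H} gives \eqref{th2a}. Then \eqref{speed} gives \eqref{th2b}. \qed

\appendix

\section{Monotonicity arguments}\label{app}

Lemmas \ref{mono} and \ref{expo} are invariant under \eqref{chv}, so we prove them for a solution $u$ of \eqref{std}. The condition $m>-1$ becomes $m>1$. We denote by $\varphi_c$ the soliton of speed $c$, and set
$$\mathsf n=\tfrac12(u^2+u_x^2),\qquad \mathsf e=\tfrac12u^2+\tfrac13u^3 .$$

\subsection{Proof of Lemma \ref{mono}}

Let $v=(1-\px^2)^{-1}(u+u^2)$, so that $u_t=-v_x$. Let $\Psi=\psi(\nu(x-mt))$ and $J=\int\Psi_x(u^2+u_x^2)$. Integration by parts gives
$$\frac d{dt}\int\Psi\,\mathsf n=\int\Psi_x(uv-\mathsf e-m\mathsf n),\qquad \frac d{dt}\int\Psi\,\mathsf e=\int\Psi_x\big(\tfrac12(v^2-v_x^2)-m\mathsf e\big).$$
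The function $g=\sqrt{\Psi_x}$ satisfies $|g_x|+|g_{xx}|\le C\nu g$. We have
$$(1-\px^2)(gv)=g(u+u^2)-2g_xv_x-g_{xx}v .$$
Hence, for $\nu$ small, $J$ is comparable to $\|gu\|_{H^1}^2$, and
$$\|gv-(1-\px^2)^{-1}(gu)\|_{H^1}\le C\nu\|gu\|_{L^2}+C\|gu^2\|_{L^2}.$$
In particular,
\begin{equation}\label{flux1}
\Big|\frac d{dt}\int\Psi\,\mathsf n\Big|+\Big|\frac d{dt}\int\Psi\,\mathsf e\Big|\le CJ .
\end{equation}
Let $0\le\vartheta<1$. Up to an error bounded by $C\nu J+CJ^{1/2}\|gu^2\|_{L^2}+C\int\Psi_x|u|^3$, the derivative $\frac d{dt}\int\Psi(\mathsf n-\vartheta\mathsf e)$ is the quadratic form in $gu$ with Fourier symbol
$$\frac12(1+\xi^2-\vartheta)\Big(\frac{1-\xi^2}{(1+\xi^2)^2}-m\Big)\le-\frac12(1-\vartheta)(m-1)(1+\xi^2).$$
If $|u|\le\delta$ for $|x-mt|\le\ell$, then $\|gu^2\|_{L^2}^2+\int\Psi_x|u|^3\le C\delta J+Ce^{-\nu\ell}$. For $\nu$ and $\delta$ small, we conclude that
\begin{equation}\label{flux2}
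\frac d{dt}\int\Psi(\mathsf n-\vartheta\mathsf e)\le-c_0J+Ce^{-\nu\ell},\qquad c_0>0 .
\end{equation}
Lemma \ref{mono} is the case $\vartheta=0$. \qed

\subsection{Proof of Lemma \ref{expo}}

Below, $\delta>0$ denotes various small constants. By standard modulation (see \cite{DiMa}), for $t$ large we may choose $C^1$ functions $y_j$ such that
$$u=\sum_jR_j+\ep,\qquad R_j=\varphi_{c_j}(\cdot-y_j),\qquad (\ep,\px R_j)_{H^1}=0,\qquad \|\ep\|_{H^1}\to0,$$
\begin{equation}\label{modul}
|\dot y_j-c_j|\le C\|\ep\|_{H^1}+C\sum_{i<N}e^{-\delta(y_i-y_{i+1})}.
\end{equation}
In particular, $y_j/t\to c_j$. For $1\le j<N$, let $\Psi_j$ and $J_j$ be as above, with $m=\frac12(c_j+c_{j+1})$ and a common small $\nu$. Set $\Psi_0=0$, $\Psi_N=1$ and $\phi_j=\Psi_j-\Psi_{j-1}$. For $t>0$, we have $\phi_j>0$ and $|\px\phi_j|\le\nu\phi_j$. For a small $\epsilon>0$, define
$$\mathcal H(t)=\sum_{j=1}^N\epsilon^{N-j}\int\phi_j\Big(\mathsf n-\frac{\mathsf e}{c_j}\Big).$$
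Up to a conserved quantity,
$$\mathcal H=\sum_{j<N}\epsilon^{N-j-1}\int\Psi_j\Big[\epsilon\Big(\mathsf n-\frac{\mathsf e}{c_j}\Big)-\Big(\mathsf n-\frac{\mathsf e}{c_{j+1}}\Big)\Big].$$
By \eqref{flux1} and \eqref{flux2}, $\dot{\mathcal H}\ge c\sum_jJ_j-Ce^{-\delta t}$ if $\epsilon$ is small enough. Moreover, $\mathcal H$ tends to
$$\mathcal H_\infty=\sum_j\epsilon^{N-j}\int\Big(\mathsf n-\frac{\mathsf e}{c_j}\Big)(\varphi_{c_j}).$$
Therefore $\mathcal D(t)=\sum_j\int_t^\infty J_j$ is finite, and
\begin{equation}\label{a1}
\mathcal H(t)-\mathcal H_\infty+c\,\mathcal D(t)\le Ce^{-\delta t}.
\end{equation}
By \eqref{flux1}, $\int\phi_j\mathsf n$ differs from its limit $\int\mathsf n(\varphi_{c_j})$ by at most $C\mathcal D$. Expanding it, we get
\begin{equation}\label{a2}
|(\ep,R_j)_{H^1}|\le C\big(\mathcal D+\|\ep\|_{H^1}^2+e^{-\delta t}\big).
\end{equation}
Finally, $\varphi_{c_j}$ is a critical point of $\int(\mathsf n-\mathsf e/c_j)$. We expand $\mathcal H$ and apply \eqref{coer}, written in the variables of \eqref{std}, to each function $\sqrt{\phi_j}\,\ep$. For $\nu$ small, this gives
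$$\mathcal H(t)-\mathcal H_\infty\ge c\|\ep\|_{H^1}^2-C\sum_j(\ep,R_j)_{H^1}^2-Ce^{-\delta t}.$$
With \eqref{a1} and \eqref{a2}, we see that $X=\|\ep\|_{H^1}^2+\mathcal D$ satisfies $X\le CX^2+Ce^{-\delta t}$. Since $X\to0$, it decays exponentially. Integrating \eqref{modul} completes the proof. \qed

\end{document}
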